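\documentclass{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\V}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Diffusion in the Poisson Lorentz gas]{Diffusion in the Poisson Lorentz gas up to the percolation threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a billiard particle among overlapping unit balls centered at the points of a Poisson process in $\R^d$, with $d\ge3$.
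Diffusive limits for this model were previously obtained by sending the density to zero.
We prove an annealed invariance principle, with a finite and strictly positive diffusion coefficient, at every fixed density below the percolation threshold of the vacant set.
No assumption is made on the complexity of the singularities.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the long time behavior of a point particle that bounces among randomly placed obstacles.
To be precise, let $\omega$ be a Poisson process of intensity $\rho$ in $\R^d$, and put a closed unit ball at each of its points.
The balls may overlap, and their complement $\V$ is called the \emph{vacant set}.
A particle starts at the origin with a uniformly distributed unit velocity, moves along straight lines in $\V$, and is reflected specularly by the balls.
This is the \emph{Poisson Lorentz gas}~\cite{Lor}.
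If $0\in\V$, then the position $X(t)$ is almost surely defined for all time.

There is a threshold $\rho_c\in(0,\infty)$ such that all components of $\V$ are bounded when $\rho>\rho_c$, and exactly one, denoted by $\V_\infty$, is unbounded when $\rho<\rho_c$ (see~\cite{MR,Pen}).
Above the threshold the particle is trapped.
Below it the particle is expected to diffuse, and simulations in three dimensions indicate that it does so all the way up to $\rho_c$~\cite{HFF}.

The rigorous results on diffusion require the density to vanish.
In the Boltzmann--Grad limit the trajectory converges to a Markovian flight process~\cite{Gal,Spo,BBS}.
Lutsko and T\'oth~\cite{LT} combined this limit with a diffusive one.
For $d=3$, unit mean free path and radius $r\to0$, they obtained Brownian motion on time scales $o(r^{-2}|\log r|^{-2})$.
They single out the invariance principle at fixed density, annealed or quenched, as the central problem of the subject.
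It is also listed as open in~\cite[\S5.6.8]{MS}, and the recent survey~\cite{DL} discusses the difficulties.
\medskip

Our main result solves the annealed problem for $d\ge3$ and all $\rho<\rho_c$.

\begin{theorem}\label{t:main}
Let $d\ge3$ and $0<\rho<\rho_c$.
There exists $\sigma\in(0,\infty)$ such that, conditionally on $0\in\V_\infty$, the processes $(X(nt)/\sqrt n)_{t\ge0}$ converge in law in $C([0,\infty),\R^d)$ to $\sigma$ times a standard Brownian motion, as $n\to\infty$.
\end{theorem}

In particular, the transition from diffusion to localization occurs exactly at the percolation threshold.

For comparison, periodic configurations reduce to billiards on compact tables.
In the plane, with finite horizon, the invariance principle goes back to~\cite{BS}.
In higher dimensions the available results long depended on an unverified bound for the \emph{complexity}, which is the number of singularities that can meet at a point~\cite{BT}.
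Canestrari, Chen and Liverani~\cite{CCL} recently removed this hypothesis for disjoint spheres with finite horizon in three dimensions.
Overlapping obstacles have edges, and for these the required estimate was obtained in the plane in~\cite{DST}.
For random configurations with bounded geometry, recurrence was studied in~\cite{Len}, and Aimino and Liverani~\cite{AL} proposed a reduction to random walks with memory.
\medskip

Our proof has two main ingredients.
The first turns the deterministic motion into a \emph{reversible} random walk.
The configuration contains a positive density of special cells in which trajectories lose memory very quickly.
Using a decomposition in the spirit of~\cite{Kal,CFF}, we select collisions in these cells at which the past and the future are exactly independent, given the ball that is hit.
Since a ball is unchanged by time reversal, the selected balls form a reversible Markov chain, and the theory of~\cite{KV,DFGW} is available.
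(See~\cite{Toth} for an earlier use of that theory in a stochastic model of the Lorentz gas.)

The second ingredient shows that the jumps of this chain have finite variance.
The danger is a thin set of trajectories which pass near edges so often that they never lose memory.
At high density we can not compare expansion with complexity, and we use the invariance of volume instead.
We show that trajectories which come within $\epsilon$ of two unrelated singularities, in a polylogarithmic time, have measure roughly $\epsilon^2$.
Indeed, such a trajectory can be deformed until a third singularity intervenes, and this produces a pair with half as many collisions in between.
From this we deduce a Sobolev inequality, which is a quantitative relative of the local ergodic theorem of Sinai and Chernov~\cite{SC,BCST}.
It says that a set of trajectories which leaks at rate $\phi$ has measure at most about $\phi^\gamma$, where
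\begin{equation}\label{e:gamma}
\gamma=\frac{d-1}{2d-3}\in\Bigl(\frac12,1\Bigr).
\end{equation}
If jumps of size $R$ occur at rate $\phi$, then they occupy measure at least about $R\phi$.
Hence $\phi$ is at most about $R^{-1/(1-\gamma)}$, and this exponent exceeds $2$.
\medskip

Several natural questions are left untouched by our arguments.
\begin{enumerate}
\item Does the invariance principle hold for almost every $\omega$, when only the initial velocity is random?
\item Is $\E|X(t)|^2$ asymptotically linear? Theorem~\ref{t:main} gives only a lower bound.
\item How does $\sigma$ behave as $\rho\uparrow\rho_c$? Simulations~\cite{HFF} suggest a power law, but our lower bound is not quantitative.
\end{enumerate}

\subsection*{Plan of this paper}
Section~\ref{s:notation} fixes notation and collects geometric facts.
Section~\ref{s:IP} constructs the reversible chain and reduces Theorem~\ref{t:main} to two estimates.
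The upper bound on jumps is proved in Section~\ref{s:upper}, using the Sobolev inequality of Section~\ref{s:sobolev}, which in turn rests on the analysis of singularities in Section~\ref{s:double}.
The lower bound on the diffusivity is proved in Section~\ref{s:lower}.
Two deformation lemmas are proved in Appendix~\ref{a:deform}, and two percolation lemmas in Appendix~\ref{a:perc}.

\section{Notation and Preliminaries}\label{s:notation}

We tile $\R^d$ by cubic \emph{cells} of side $4\Lambda$, where $\Lambda$ is a large integer depending only on $d$.
Constants denoted by $C$, or implied by $\lesssim$, may depend on $d$, $\rho$ and $\Lambda$.
Those denoted by $C_d$ depend on $d$ alone, and not on $\Lambda$.

\subsection{Flights and words.}
For $c\in\omega$ let $B_c$ be the corresponding ball, and put $g_c(q)=|q-c|-1$ and $n_c=\nabla g_c$.
The \emph{clearance} of a point is $\cl(q)=\min\{1,\min_cg_c(q)\}$.

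A \emph{flight} is the part of a trajectory between consecutive collisions.
We only consider flights in $\V_\infty$.
They carry the \emph{flux} measure $\nu$, induced by the invariant measure on oriented lines.
It is preserved by the collision map $T$ and by time reversal, and Liouville measure is the product of flux and time (see~\cite{CM}).
For a flight $x$ we list the balls hit by its trajectory as $(c_j)_{j\in\Z}$, so that $x$ goes from $c_0$ to $c_1$.
We say that $x$ \emph{starts in} a set if $c_0$ belongs to it.
A finite sequence of balls is a \emph{word}.

If $f(\omega,x)$ is invariant under the translations that preserve the tiling, its \emph{intensity} $\bar\nu(f)$ is the expected integral of $f$ over the flights starting in a given cell.
By mass transport, $\bar\nu$ is a finite $T$-invariant measure.

\subsection{Paths and margins.}
A \emph{path} is a broken line $q_0,\dots,q_{n+1}$ which is reflected specularly by $B_{c_j}$ at $q_j$ for $1\le j\le n$, and which is a piece of a trajectory between $q_1$ and $q_n$.
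Its two \emph{end segments} are allowed to cross balls, and its other segments are flights.
We write $\tau_j$ and $v_j$ for the length and direction of $[q_j,q_{j+1}]$, and put $n_j=q_j-c_j$ and $u_j=v_j\cdot n_j>0$.
By convexity, a path is the unique shortest broken line with its endpoints that touches the balls of its word in order.

A path has two kinds of \emph{sites}.
The first are its collisions.
If $H_j$ is the union of the two half lines from $q_j$ that contain the adjacent segments, the \emph{depth} of the collision is
\[
\mu_j=\min\Bigl\{u_j^2,\ \inf_{q\in H_j}\ \inf_{c\ne c_j}\max\{g_{c_j}(q),g_c(q)\}\Bigr\}.
\]
The second are \emph{near misses}, that is, interior points of flights at which some $g_c$ has a minimum.
The depth of a near miss is that minimum.
The \emph{margin} of a path is the least depth of its sites, or $1$ if there are none.
For a piece of an actual trajectory, we also count collisions at its endpoints and near misses on its end segments.

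Suppose $\mu_j\ge\xi$, and a segment of length $\tau$ adjacent to $q_j$ ends at distance at least $\xi$ from $B_{c_j}$.
Then $\xi\le u_j\tau+\tau^2/2$ and $\xi\le u_j^2$, so
\begin{equation}\label{e:utau}
u_j\tau\ge\xi/2.
\end{equation}
This applies whenever the segment ends at a point where $g_c<\xi$ for some $c\ne c_j$, and in particular to flights.

By the Mecke formula, the mean flight length is finite, and
\begin{equation}\label{e:one}
\bar\nu(\text{the flight has margin at most }\epsilon)\le C\epsilon.
\end{equation}
Indeed, $u_j$ has density $O(u)$ near $0$.
If $\mu_j\le\epsilon<u_j^2$, then some center is at distance between $1$ and $1+2\epsilon/u_j$ from $q_j$.
A near miss of depth at most $\epsilon$ requires a center in a set of volume $O(\epsilon\tau)$.

For a fixed word let $\cL(q_0,q_{n+1})$ be the length of the path.
If the endpoints range over two transversal hypersurfaces, the flux of these paths is $\Delta\,dq_0\,dq_{n+1}$, where $\Delta=|\det\partial_{q_0}\partial_{q_{n+1}}\cL|$.
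If the path is divided into parts at points on further hypersurfaces, taking a Schur complement gives
\begin{equation}\label{e:schur}
\Delta=\frac{\prod_k\Delta_k}{\det\mathbf H},
\end{equation}
where $\mathbf H$ is the Hessian of the total length in the division points (compare~\cite{BoT}).

\begin{lemma}\label{l:deform}
Consider a path with $n$ collisions, whose margin and length are at least $\xi$, and whose end segments satisfy~\eqref{e:utau}.
If its endpoints are moved by at most $r\le\xi/(C_d(n+1)^2)$, it deforms smoothly into a path with the same word.
\begin{enumerate}[(i)]
\item Its points move by $O(r)$, and depths change by a factor $1+O(r/\xi)$.
A piece of a trajectory with margin at least $\xi$ remains one, provided each endpoint is fixed or has clearance at least $\xi$.
\item On hyperplanes perpendicular to the end segments, $\Delta$ changes by a factor $1+O((n+1)^2r/\xi)$.
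\item The Hessian of $\cL$ in $q_{n+1}$ lies between $1/\cL$ and $1/\tau_n$ on $v_n^\perp$.
The third derivatives of $\cL$ in $q_{n+1}$ are $O((n+1)/(\xi\tau_n))$, and all its third derivatives are $O((n+1)/\xi^2)$.
\end{enumerate}
\end{lemma}

During a deformation a near miss can appear or disappear only at a collision of no greater depth, so this does not affect margins.

\begin{lemma}\label{l:contract}
Consider two pieces of trajectories with the same word, in a region where every segment of length $\ell\ge1$ passes within $1/2$ of a center.
At corresponding collisions and segments that are at least time $t$ from both ends,
\[
u\,|q-q'|^2+\tau\,|v-v'|^2\le Ce^{-t/(C\ell)}.
\]
If the pieces have the same final point, only the time from the initial end matters.
\end{lemma}

Both lemmas are proved in Appendix~\ref{a:deform}.

\subsection{Chambers.}
A cell with center $z$ is a \emph{chamber} if it contains exactly one point of $\omega$ within distance $1$ of each of the points
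\[
z\pm\Lambda e_d+y,\qquad y\in10\Z^{d-1}\times\{0\},\quad|y|\le\Lambda/100,
\]
and no other points of $\omega$.
This has positive probability.
The balls of a chamber are called \emph{stations}, and they form two \emph{layers}.
A segment joining stations in opposite layers is nearly parallel to $e_d$ and meets no third ball.
We say that a vacant set contains the chamber if it contains $z$.

\subsection{Scales and good boxes.}
Let $R$ be a large parameter, and put
\[
\alpha=\frac1{100d},\qquad t_*=\log^4R,\qquad L=4\Lambda\lceil\log^5R\rceil,\qquad\eta=L^{-2d}.
\]
The symbol $\Xi$ denotes a quantity of the form $\exp((\log\log R)^C)$, which may change from line to line.
We write $a\la b$ if $a\le\Xi b$.
Note that $\Xi=R^{o(1)}$, and that raising $\Xi$ to the power $(\log\log R)^C$ gives a quantity of the same form.

Group the cells into \emph{boxes} of side $L$, and let $kQ$ be the concentric dilate of a box $Q$.
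We call $Q$ \emph{good} if the following hold in $20Q$.
\begin{enumerate}[(G1)]
\item Every ball of radius $5$ contains at most $\log L$ centers, and every segment of length $\log^2L$ passes within $1/2$ of a center.
\item Centers are $\eta$-separated, and no set of centers has a smallest enclosing ball with radius in $[1-\eta,1+\eta]$.
\item Let $y,\theta,l\in[R^{-20},1]$ be dyadic. Then the phase points $(q,v)$ with $|g_a(q)|\le y$, $|v\cdot n_a(q)|\le\theta$ and $|g_b(q)|,|g_c(q)|\le l$, for some distinct centers $a,b,c$, have volume at most $L^{d+1}y\theta l^2$.
\item Every component of $\V\cap4Q$ that meets $2Q$ and $\partial(4Q)$ contains a chamber.
\end{enumerate}

\begin{lemma}\label{l:good}
A box is good with probability tending to $1$ as $R\to\infty$.
There exist $N\la1$ and $\eta_1\ga1$ such that the following hold in $19Q$ when $Q$ is good.
\begin{enumerate}[(a)]
\item A trajectory has at most $N$ collisions in time $L$.
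\item A vacant segment of length $l\le1$ on which the clearance reaches $y$ has a subsegment of length $\ga l$ on which $\cl\ga\max\{y,l^2\}$.
In each unit of time a trajectory spends time at least $\eta_1$ at clearance at least $\eta_1$.
\item If two points with clearance at least $\eta_1$ are joined by a vacant curve, they are joined within distance $1$ of it by a curve with clearance at least $\eta_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ be vacant.
By (G2), the centers within $1+\eta$ of $q$ lie within $1-\eta$ of some point $z$, so their balls all contain $B(z,\eta)$.

We use the theorem of Burago, Ferleger and Kononenko~\cite{BFK}.
Suppose $k$ smooth convex bodies have a common point, and $\dist(\cdot,\bigcap_IB_i)\le M\max_I\dist(\cdot,B_i)$ for every subfamily $I$.
Then a trajectory in their complement has at most $(16(M+2))^{2(k-1)}$ collisions.
Moving a point towards $z$ shows that here $M=2/\eta$ is admissible, and $k\le\log L$.
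This bounds the number of collisions in time $\eta$, and gives~(a).

On the segment in~(b), each of the at most $\log L$ relevant quadratics $|q-c|^2-1$ is nonnegative and has maximum at least $\max\{y,l^2/4\}$.
It is less than $\epsilon$ times its maximum on an interval of length $O(\sqrt\epsilon\,l)$.
This gives the first claim of~(b), and the second follows by considering a flight of length at least $1/(N+1)$.

For~(c), note that $(q-z)\cdot n_c(q)\ge\eta$ for all the above centers.
A partition of unity gives a bounded vector field along which every $g_c$ with value less than $\eta/2$ increases at rate $\eta/2$.
We push the curve along this field for a time $2\eta_1/\eta$.

Condition (G1) has probability tending to $1$ by a union bound, and (G3) by Markov's inequality.
A smallest enclosing ball is determined by $k\le d+1$ points, and the density of $k$-tuples with enclosing radius at most $r$ is proportional to $r^{d(k-1)}$.
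So (G2) fails with probability $O(L^d\eta)$.
Given (G1) and (G2), the vector field joins each vacant point of $2Q$ to a nearby point of the grid $(\eta_1/d)\Z^d$.
Thus (G4) follows from Lemma~\ref{l:chamber} and a union bound.
\end{proof}

\section{The Invariance Principle.}\label{s:IP}

\subsection{Proof of Theorem~\ref{t:main}.}
Using auxiliary randomness, we will declare certain collisions with stations to be \emph{cuts}.
The word between consecutive cuts, together with some labels, is an \emph{excursion}.
We write $\bar e$ for the time reversal of an excursion $e$.
The construction commutes with the translations that preserve the tiling.

\begin{proposition}\label{p:cuts}
For almost every $\omega$ there are numbers $h(c)\ge0$ and $p(e)=p(\bar e)\ge0$ with the following property.
The flux of trajectories with a cut at the station $c$, followed by excursions $e_1,\dots,e_k$ ending at $c'$, is
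\begin{equation}\label{e:markov}
h(c)\,p(e_1)\cdots p(e_k)\,h(c'),\qquad k\ge0.
\end{equation}
\end{proposition}

\begin{proposition}\label{p:upper}
Almost every trajectory in $\V_\infty$ has infinitely many cuts in both time directions.
The intensity of excursions with diameter at least $s$ is $O(s^{-2-1/(3d)})$.
\end{proposition}

Consequently, the stations $Y_0,Y_1,\dots$ at successive cuts form a Markov chain, given $\omega$, which is reversible with respect to the weights $h(c)^2$.
Let $\Prob_0$ be the normalized restriction of $\bar\nu$ to the flights that leave a cut.

\begin{proposition}\label{p:lower}
Almost surely $h>0$ at all stations in $\V_\infty$, and these stations communicate.
Moreover,
\begin{equation}\label{e:dirichlet}
\inf_\psi\E_0\bigl|(Y_1-Y_0)\cdot e_1+\psi(\omega,Y_1)-\psi(\omega,Y_0)\bigr|^2>0,
\end{equation}
where $\psi$ ranges over bounded functions invariant under translations of the tiling.
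\end{proposition}

We take these propositions for granted for now, and deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Under $\Prob_0$ the pairs $(\omega,Y_k)$, taken modulo translations of the tiling, form a stationary reversible Markov chain.
By Proposition~\ref{p:lower} an invariant function depends only on $\omega$, so this chain is ergodic.
The increment $Y_1-Y_0$ is an antisymmetric function of two consecutive states, and it is square integrable by Proposition~\ref{p:upper}.

These are the hypotheses of the theorem of De Masi, Ferrari, Goldstein and Wick~\cite[Theorem~2.1]{DFGW}.
It states that $Y_{\lfloor nt\rfloor}/\sqrt n$ converges in law to a Brownian motion.
The variance in the direction $e_1$ is, in variational form, the infimum in~\eqref{e:dirichlet}.

Given the stations, the excursions are independent, so they also form an ergodic sequence.
This sequence determines the trajectory (see Section~\ref{s:cuts}).
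The mean duration $\bar t$ of an excursion is finite because $\bar\nu(\tau)<\infty$, and the $k$-th cut occurs at time $(1+o(1))k\bar t$.
The largest diameter among the first $n$ excursions is $o(\sqrt n)$, since diameters are square integrable.
Hence, under $\Prob_0$, the rescaled trajectory converges to a Brownian motion whose variance in the direction $e_1$ is positive.

Removing one excursion does not change the limit.
By ergodicity, the convergence therefore holds under every law that is absolutely continuous with respect to $\Prob_0$ (this is Eagleson's principle, see~\cite[Theorem~1]{Zwe}).
The law of $X(t)-X(0)$ is unchanged if we start uniformly in a cell, conditioned on starting in $\V_\infty$.
Seen from the last cut before time $0$, this trajectory has such an absolutely continuous law.
Finally, the law of $X$ is rotation invariant, so the limiting covariance is a multiple of the identity.
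\end{proof}

\subsection{Constructing the cuts (Proposition~\ref{p:cuts}).}\label{s:cuts}
The idea is to write the flux as a product of nearly local weights, and to give each weight a random range.

A collision with a station is a \emph{mark} if the preceding and following collisions are both with the opposite layer of the same chamber.
A \emph{link} is a word that leads from one mark to the next.
This is a combinatorial condition, and links with matching stations can be concatenated freely.
A \emph{string} is such a concatenation which is either bi-infinite, or finite and completed on each side by an \emph{end link}.
An end link is a segment from the outermost mark to a prescribed point on a sphere of the opposite layer.
Strings need not come from trajectories.
In this subsection $c_k$ denotes the station of the $k$-th mark, and link $k$ joins marks $k-1$ and $k$.

Let $\cL_k(q,q')$ be the least length of a broken line from $q$ to $q'$ that touches the intermediate balls of link $k$ in order.
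This function is convex.
Near the stations it is also semiconcave with constant $C_d/\Lambda$, because the first and last segments have length at least $\Lambda$.
So its gradient is $C_d/\Lambda$-Lipschitz.
The vector $w_k=-\nabla_{q_k}(\cL_k+\cL_{k+1})$ is a sum of two nearly parallel unit vectors, and the reflection law at the marks reads
\[
q_k=c_k+w_k/|w_k|.
\]
The right side is a $C_d/\Lambda$-contraction in the supremum norm.
Hence each string determines its points $q_k$.
If two strings agree within distance $r$ of mark $k$, their points $q_k$ differ by at most $2(C_d/\Lambda)^r$.

Call link $k$ \emph{realized} if its minimizer from $q_{k-1}$ to $q_k$ is a piece of a trajectory with positive margin.
In this case its \emph{badness} is the maximum of its length, its number of flights, and the reciprocal of its margin.
We let $\Delta_k$ be its flux density on the two spheres, and $S_k$ be the Euclidean Hessian of $\cL_k$ compressed to the tangent spaces at marks.
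For other links we put $\Delta_k=0$ and $S_k=0$.

Let $S=\sum_kS_k$, and let $A$ be the block diagonal matrix with blocks $|w_k|I$.
Then $\|A^{-1}S\|\le C_d/\Lambda$.
Define
\[
z_k=|w_k|^{d-1}\exp\tr\bigl[\log(I+A^{-1}S)\bigr]_{kk},\qquad W_k=\frac{\Delta_k}{\sqrt{z_{k-1}z_k}},
\]
with $z=1$ at the outer points of end links.
When all links are realized, $A+S$ is the Hessian of the total length on the product of the spheres at the marks.
By~\eqref{e:schur}, the flux density of a finite string, with respect to its two outer points, is exactly $\prod_kW_k$.
This remains true when some link is not realized, since both then vanish.
Note that $W_k$ is within a factor $C_d$ of $\Lambda^{1-d}$ for a link consisting of a single flight between marks.

Let $W_k^{(r)}$ be the infimum of $W_k$ over all strings with the same links within distance $r$ of link $k$, and put $W_k^{(-1)}=0$.
These functions are universally measurable, increasing in $r$, and invariant under reversal.
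We claim that there exists $\kappa=\kappa(d)>0$, independent of the large number $\Lambda$, such that
\begin{equation}\label{e:stable}
W_k^{(r)}\ge(1-\Lambda^{-\kappa r})W_k
\end{equation}
whenever all links within distance $r$ of link $k$ are realized with badness at most $b=\Lambda^{\kappa r}$.
Since badness is at least $\Lambda$, this condition forces $r\ge1/\kappa$.

To see~\eqref{e:stable}, take a competing string.
The marks within distance $r/2$ move by at most $(C_d/\Lambda)^{r/3}$.
Segments between opposite layers are unobstructed, so Lemma~\ref{l:deform} shows that the corresponding links remain realized.
Their $S_j$ and $\log\Delta_j$ change by at most $b^{C_d}(C_d/\Lambda)^{r/3}$.
More distant links enter the power series for $z_k$ only through terms of order at least $r/3$.
The claim follows.

Now consider a trajectory with a mark.
By Poincar\'e recurrence it almost surely defines a bi-infinite string.
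By~\eqref{e:one} and Markov's inequality, links of badness greater than $b$ have intensity $O(1/b)$.
So badness grows at most polynomially along the string, and $W_k^{(r)}\uparrow W_k$.
With independent uniform variables $V_k\in(0,1)$, define the \emph{radii}
\[
r_k=\min\{r:W_k^{(r)}\ge V_kW_k\}.
\]
Link $k$ \emph{covers} the marks lying between two of the links $k-r_k,\dots,k+r_k$.
A \emph{cut} is a mark that is not covered.
The labels of an excursion are its radii, and its weight is
\[
p(e)=\prod_{k\in e}\bigl(W_k^{(r_k)}-W_k^{(r_k-1)}\bigr).
\]
This depends only on $\omega$ and $e$, and is invariant under reversal.

\begin{proof}[Proof of Proposition~\ref{p:cuts}]
Consider the finite string formed by the links of $e_1,\dots,e_k$, by $n$ further links on each side, and by the two end links that follow.
Define radii from the weights of this finite string, using the same variables $V_j$.
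The joint density of the string and its radii is $\prod_j(W_j^{(r_j)}-W_j^{(r_j-1)})$.
At a cut, no factor depends on both sides.
Hence the event in the proposition, defined with these radii, has flux
\[
Z_n(c)\,p(e_1)\cdots p(e_k)\,Z_n(c').
\]
Here $Z_n(c)$ is the total weight of the one sided strings from $c$, with $n$ links and an end link, that do not cover their first mark.
The same function occurs on both sides by reversal.

As $n\to\infty$, each weight converges to its value in the bi-infinite string.
So each radius is almost surely eventually equal to its value there.
By~\eqref{e:stable}, the probability that a link at distance more than $j$ covers a given mark tends to $0$ as $j\to\infty$, uniformly in $n$.
Thus the fluxes converge.
The case $k=0$ shows that $h(c)=\lim Z_n(c)$ exists, and~\eqref{e:markov} follows.
\end{proof}

\subsection{Long stays in a chamber.}
We will find cuts inside long alternating words.
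There are at least $(\Lambda^{d-1}/C_d)^{2k+3}$ words of length $2k+3$ that alternate between the layers of a chamber, and each has flux at least $(\Lambda^{1-d}/C_d)^{2k+2}$.
Their total flux is therefore at least $C_d^{-k}$, with a rate independent of $\Lambda$.
Put
\[
m=\Bigl\lceil\frac{400\log R}{\kappa\log\Lambda}\Bigr\rceil,
\]
and call $2m+3$ consecutive collisions with an alternating word a \emph{visit}.
We choose $\Lambda$ so large that, for large $R$,
\begin{equation}\label{e:visit}
\text{the visits to each chamber have flux at least }R^{-\alpha}.
\end{equation}
A piece of a trajectory is \emph{sound} if it begins and ends with disjoint visits, has at most $R^{30}$ flights, has length at most $R^{40}$, and has margin at least $R^{-70}$.

\begin{lemma}\label{l:visits}
The following hold.
\begin{enumerate}[(i)]
\item The intensity of visits such that none of the next $\log^3R$ visits has a cut at its middle is $O(R^{-30})$.
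\item The sum of $h(c)^{-2}$, over the stations of $\V_\infty$ in a given cell, has finite expectation.
\item There exists $p_0=p_0(R)>0$ with the following property.
Let $c,c'$ be the middle stations of the two visits of a sound piece, or let them lie in opposite layers of a chamber.
Then the flux of cuts at $c$ that are followed by a cut at $c'$ within $R^{30}$ excursions is at least $p_0h(c)h(c')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that an alternating word of length $2k+3$ on a trajectory has a \emph{local cut} if its middle is not covered by any link within distance $k/2$.
Single flight links have radius $0$ with probability at least $1/C$, and have bounded badness.
So~\eqref{e:stable} shows that a local cut has conditional probability at least $1/C$, given the trajectory.
For disjoint words these events are conditionally independent.

A local cut is a cut unless it is covered by a link of radius at least $k/2$.
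By~\eqref{e:stable}, links of radius greater than $r$ have intensity $O(r\Lambda^{-\kappa r})$.
Hence local cuts that are not cuts have intensity $O(\Lambda^{-\kappa k/4})$.
With $k=m$ this gives~(i), since any $\log^3R$ visits include at least $\log^2R/C$ disjoint ones.

In each chamber the local cuts have flux at least $C_d^{-k}/C$.
By Markov's inequality, the probability that a given cell is a chamber of $\V_\infty$ with $\sum h(c)^2<C_d^{-k}/(2C)$ is $O(C_d^k\Lambda^{-\kappa k/4})$.
For large $\Lambda$ the reciprocal of this sum is therefore integrable.
Also $Z_{n+1}(c)\ge Z_n(c')/C$ for stations in opposite layers, so the values of $h$ in a chamber are comparable.
This gives~(ii).

For~(iii), sum~\eqref{e:markov} over all radii on the word from $c$ to $c'$.
The result is $h(c)h(c')\prod_kW_k^{(j_k)}$, where $j_k$ is the number of links between link $k$ and the nearer end.
If $j_k<m$ the link is a single flight, and otherwise~\eqref{e:stable} applies with $r=m$.
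In both cases the factor is bounded below in terms of $R$ (for $\Delta_k$ use~\eqref{e:delta}).
\end{proof}

\section{Upper Bounds on the Jumps.}\label{s:upper}

\subsection{Proof of Proposition~\ref{p:upper}.}
We first bound the distance travelled between visits.
Fix $R$.
A \emph{gap} is a run of consecutive flights such that no visit ends at a collision in its interior.
Its diameter is that of the centers of its balls.
Let $\phi(s)$ be the supremum of the intensities of stationary families of disjoint gaps with diameter at least $s$.

Put $F_s(x)=0$ if there exists $0\le j\le R^{20}$ such that a visit ends at $c_j$ and $\diam\{c_0,\dots,c_j\}\le s$.
Otherwise put $F_s(x)=1$.

\begin{lemma}\label{l:occupy}
For any box $Q$ and any $s\ge1$,
\[
\E\Bigl[\mathbf 1_{\{Q\text{ good}\}}\int_{c_0\in\frac32Q}F_s\,d\nu\Bigr]\la R^{2\alpha}\bigl(\phi(s)+R^{-20}\bigr)^\gamma+R^{-10}.
\]
\end{lemma}

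\begin{proof}[Proof of Proposition~\ref{p:upper}]
Goodness has a bounded range of dependence, and probability tending to $1$.
Let $R/C\le s\le R$.
By a Peierls argument, with probability at least $1-e^{-s/(CL)}$, every curve of diameter at least $s$ that starts near a given cell meets at least $s/(CL)$ good boxes.

A gap of diameter at least $3s$ has an initial part of diameter at least $s$ on which $F_s=1$, except possibly on the first flight.
A flight that meets a good box $Q$ is short and starts in $\frac32Q$.
So Lemma~\ref{l:occupy} and mass transport give
\[
\phi(3s)\la R^{2\alpha-1}\bigl(\phi(s)+R^{-20}\bigr)^\gamma+R^{-10}.
\]
The contraction $\beta\mapsto1-2\alpha+\gamma\beta$ has fixed point $(1-2\alpha)(2+\frac1{d-2})>2+\frac1{2d}$.
Starting from $\phi\le C$ and iterating a bounded number of times, we obtain, for large $R$,
\begin{equation}\label{e:phi}
\phi(R)\le R^{-2-1/(2d)}.
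\end{equation}
An excursion of diameter at least $R\log^4R$ contains either a gap of diameter at least $R$, or more than $\log^3R+2$ visits.
So the tail bound follows from~\eqref{e:phi} and Lemma~\ref{l:visits}(i).

Lemmas~\ref{l:good} and~\ref{l:occupy} also show that $\bar\nu(F_R)\to0$.
If the trajectories without cuts had positive intensity, their visits would therefore have intensity at least $R^{-20}/C$.
This contradicts Lemma~\ref{l:visits}(i).
Poincar\'e recurrence now gives infinitely many cuts in both directions.
\end{proof}

\subsection{The measure of long gaps (Lemma~\ref{l:occupy}).}
The \emph{duration} of a word is the least length of a broken line that touches its balls in order.
It differs by at most $4$ from the length of any piece of a trajectory that runs through the word.
The \emph{past window} $w^-(x)$ of a flight is the shortest word $(c_{-k},\dots,c_0)$ with duration at least $t_*$.
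The \emph{future window} $w^+(x)$ is the shortest such word $(c_1,\dots,c_k)$.

We need two facts about windows.
The first is our Sobolev inequality, which says that a function of the past that is close to a function of the future is nearly constant.

\begin{proposition}\label{p:sobolev}
Let $Q$ be good, and let $f^\pm(x)\in[0,1]$ depend only on $w^\pm(x)$.
Put
\[
\cE=\int_{c_0\in9Q}|f^+-f^-|^2\,d\nu.
\]
For each component $\mathcal C$ of $\V_\infty\cap7Q$ there exists $t\in[0,1]$ with the following property.
For every $\lambda>0$, the phase points over $\mathcal C$ with clearance at least $\eta_1$ and $|f^--t|>\lambda$ have Liouville measure
\[
\la(\cE/\lambda^2)^\gamma+R^{-10}.
\]
\end{proposition}

The second fact says that a window almost separates the past from the future.
Let $\cX$ be the set of flights $x$ for which one of the following holds:
\begin{itemize}
\item some flight $T^jx$ with $|j|\le R^{30}$ has margin less than $R^{-60}$;
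\item some segment of length $\log^2R$, within distance $R^{40}$ of $x$, stays at distance more than $1/2$ from all centers;
\item one of the two windows has more than $R^{25}$ balls.
\end{itemize}
If only the last condition holds, then half the flights of that window are shorter than $R^{-24}$.
So~\eqref{e:utau}, \eqref{e:one} and mass transport give $\bar\nu(\cX)=O(R^{-20})$.

\begin{lemma}\label{l:swap}
The following hold for large $R$.
\begin{enumerate}[(i)]
\item Let $x,x'\notin\cX$, and suppose a word $w$ is a window of both.
Take pieces of their trajectories which contain these windows and lie within $R^{30}$ flights of $x$ and $x'$.
Then there is a piece of a trajectory, with margin at least $R^{-61}$, whose word follows the first piece until the end of $w$ and the second piece afterwards.
\item Under $\nu(\,\cdot\mid w^-=w)$, the joint law of $(c_j)_{-R^{30}\le j\le0}$ and $(c_j)_{0<j\le R^{30}}$ is within $C(\nu(\cX\mid w^-=w)+R^{-20})$ of the product of its marginals, in total variation.
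\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:occupy}]
Write $F=F_s$.
Between the ends of consecutive visits, $F$ changes from $1$ to $0$ at most once.
When it does, the remaining gap has diameter at least $s$, or has at least $R^{20}$ flights.
Changes in the opposite direction have the same intensity, so
\[
\bar\nu(|F\circ T-F|)\lesssim\phi(s)+R^{-20}.
\]
Define
\[
U=\nu(F\mid w^-),\qquad f^-=\sqrt{U+R^{-20}}-R^{-10},\qquad\Theta(u)=(u+R^{-20})\log(u+R^{-20}).
\]
Since $\Theta(U)$ and $\Theta(U\circ T)$ have the same intensity, the inequality $b\log(b/a)-b+a\ge(\sqrt b-\sqrt a)^2$ gives
\[
\bar\nu\bigl(|f^-\circ T-f^-|^2\bigr)\le-\bar\nu\bigl(\Theta'(U)(U\circ T-U)\bigr).
\]
In the last factor we may replace $U$ by $F$, by the definition of $U$.
We may also replace $U\circ T$ by $F\circ T$, with an error $O(R^{-20}\log R)$.
This follows from Lemma~\ref{l:swap}(ii) at the flight $Tx$, because $U(x)$ depends on its past, and $F(Tx)$ on its past window and its future.
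Thus
\begin{equation}\label{e:energy}
\E\,\cE'\la\phi(s)+R^{-20},\qquad\text{where }\cE'=\int_{c_0\in10Q}|f^-\circ T-f^-|^2\,d\nu.
\end{equation}

Let $Q$ be good.
If $w^+(x)$ ends with $c_k$, put $f^+(x)=f^-(T^kx)$.
This depends only on $w^+(x)$, and $\cE\la\cE'$ since $k\le N$.
By (G4), each component $\mathcal C$ of $\V_\infty\cap7Q$ that meets $2Q$ contains a chamber, and there are $\la1$ such components.
On the flights that leave the end of a visit we have $f^-=0$.
So Proposition~\ref{p:sobolev} with $\lambda=t/2$, together with~\eqref{e:visit}, gives $t^2\la R^{2\alpha}\cE$.
Integrating the bound in Proposition~\ref{p:sobolev} against $\lambda\,d\lambda$, and using $\gamma<1$, we find
\[
\int_{\{q\in2Q,\ \cl(q)\ge\eta_1\}}(f^-)^2\,dq\,dv\la R^{2\alpha}\cE^\gamma+R^{-10}.
\]
By Lemma~\ref{l:good}, within unit time and $N$ collisions of the start of any flight, the trajectory spends time $\eta_1$ at clearance $\eta_1$.
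Hence
\[
\int_{c_0\in\frac32Q}F\,d\nu=\int_{c_0\in\frac32Q}U\,d\nu\la R^{2\alpha}(\cE')^\gamma+R^{-10}.
\]
Jensen's inequality and~\eqref{e:energy} finish the proof.
\end{proof}

\subsection{Exchanging futures (Lemma~\ref{l:swap}).}

\begin{proof}[Proof of Lemma~\ref{l:swap}]
Call a quantity negligible if it is smaller than every power of $R$.
On the flight that is halfway through $w$ in time, the first piece has a point equidistant from the two balls it joins.
This point has clearance at least $R^{-60}$.
Place a small perpendicular disc there.
By Lemma~\ref{l:contract}, the second piece crosses this disc with a negligibly different position and velocity.

Keep the four outer endpoints fixed.
Let $\Psi,\Psi'$ be the lengths from the two initial points to a variable point of the disc, and let $\Phi,\Phi'$ be the lengths from there to the two final points.
By Lemma~\ref{l:deform}, these are defined on a disc of radius $R^{-C}$.
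Their Hessians lie between $R^{-C}$ and $R^C$, and their third derivatives are at most $R^C$.
Since $\nabla(\Psi+\Phi')$ is negligible at the center, $\Psi+\Phi'$ has a critical point at a negligible distance.
This gives~(i).

For~(ii), perform the exchange in both directions, with pieces running from collision $-\lfloor R^{30}\rfloor$ to collision $\lfloor R^{30}\rfloor$.
This is an injective map on pairs of flights outside $\cX$ with past window $w$, and it simply swaps the final endpoints.
By the last part of Lemma~\ref{l:contract}, $\nabla\Psi-\nabla\Psi'$ is negligible on the whole disc.
By interpolation, so is $D^2\Psi-D^2\Psi'$.
Formula~\eqref{e:schur} and Lemma~\ref{l:deform}(ii) now show that the Jacobian of the map, with respect to $\nu\otimes\nu$, differs negligibly from $1$.
Hence the law of two independent samples is nearly invariant under exchanging their futures, with the stated error.
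This proves~(ii).
\end{proof}

\section{A Sobolev Inequality for the Billiard Flow.}\label{s:sobolev}

\subsection{Proof of Proposition~\ref{p:sobolev}.}
Fix a good box $Q$.
Let $\Pi$ be a $(d-1)$-dimensional disc of radius $\eta_1/4$, centered at a point of $\V_\infty\cap8Q$ with clearance at least $\eta_1$.
We describe a flight crossing $\Pi$ in a given sense by $x=(q,\hat v)$, where $\hat v$ is the projection of its velocity on $\Pi$.
The flights with $|\hat v|\le1/2$ form a \emph{chart} in $\R^D$, where $D=2d-2$, and flux is Lebesgue measure in these coordinates.
Note that $2\gamma=D/(D-1)$.

The \emph{past piece} of $x$ runs from the first collision of $w^-(x)$ to $q$, and the \emph{future piece} runs from $q$ to the last collision of $w^+(x)$.
Let $\mu^-(x)$ and $\mu^+(x)$ be their margins.
If $\mu^-(x)\ge\xi$, where $\xi\le\eta_1/8$, we can fix the initial point of the past piece and move $q$ in $\Pi$ by up to $b\le\xi/\Xi$.
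We call the resulting set of flights the \emph{past leaf} of radius $b$.
By Lemma~\ref{l:deform} it is a graph $\hat v=\nabla\Psi(q)$, with
\begin{equation}\label{e:leaf}
\Xi^{-1}\le D^2\Psi\le C/\eta_1,\qquad|D^3\Psi|\la1/\xi.
\end{equation}
On this leaf $f^-$ is constant, $\mu^-\ge\xi/2$, and the conditional density of the flux in $q$ varies by a bounded factor.
\emph{Future leaves} $\hat v=-\nabla\Phi(q)$ are defined in the same way.

The next lemma contains all we need to know about singularities.

\begin{lemma}\label{l:double}
For $R^{-10}\le\xi\le\eta_1/8$ there is a subset $\cD_\xi$ of the chart such that:
\begin{enumerate}[(i)]
\item $|\cD_\xi|\la\xi^2$.
\item Outside $\cD_\xi$ we have $\max\{\mu^-,\mu^+\}\ge\xi$.
\item If $\mu^-(x)\ge\xi$ and $s\le b\le\xi/\Xi$, then the points $y\notin\cD_\xi$ with $\mu^+(y)\le s$ form a fraction $\la s/b$ of the past leaf of $x$ of radius $b$.
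The same holds with past and future interchanged.
\end{enumerate}
\end{lemma}

It implies that $f^-$ is nearly constant on any ball that contains little of this set.

\begin{lemma}\label{l:local}
There exists $\Xi_1\la1$ such that the following holds.
Let $B$ be a ball of radius $\delta\in[R^{-10},\eta_1\Xi_1^{-2}]$ in the middle half of the chart, and let $B^*$ be its concentric dilate by $\Xi_1$.
Then there exist $t_B\in[0,1]$ and $E_B\subset B$ with
\[
|E_B|\la|\cD_{\Xi_1\delta}\cap B^*|,\qquad\int_{B\setminus E_B}|f^--t_B|^2\la\int_{B^*}|f^+-f^-|^2.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:sobolev}]
Fix a cube $P_0$ of side $\eta_1\Xi_1^{-3}$ near the center of a chart.
Let $\delta_0$ be a dyadic fraction of this side that is comparable to $\max\{\sqrt\cE/\lambda,R^{-10}\}$.
If there is none, the bound is trivial.

For each dyadic subcube $P$ of side $\delta\ge\delta_0$, apply Lemma~\ref{l:local} to the ball $B$ circumscribed about $3P$.
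Write $t_P=t_B$ and $e_P^2=\delta^{-D}\int_{B^*}|f^+-f^-|^2$, and call $P$ \emph{clean} if $|E_B|\le4^{-D}|P|$.
For each of the $O(\log R)$ values of $\delta$, summing over cubes of side $\delta$ gives
\begin{equation}\label{e:cubes}
\sum_{P\text{ unclean}}\delta^{D-1}\la\delta,\qquad\sum_P\delta^{D-1}e_P^2\la\frac\cE\delta.
\end{equation}
If clean cubes $P,P'$ are neighbors of equal size, or are parent and child, then $|t_P-t_{P'}|\la e_P+e_{P'}$.
Let $g$ equal $t_P$ on each cube of side $\delta_0$.
Then $|\{|f^--g|>\lambda\}|\la\delta_0^2$.

We claim that $g$ has oscillation $\la\lambda$ on all lines parallel to a given axis, apart from a set of lines of measure $\la\delta_0$.
Call a cube of side $\delta$ that meets a line \emph{active} for it if, within sup distance $2\delta$, there is an unclean cube of side at most $2\delta$ that meets the same line.
By~\eqref{e:cubes}, the number of active cubes of side $\delta$, integrated over lines, is $\la\delta$.
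By Cauchy--Schwarz, the sum of $e_P$ over all active cubes has integral $\la\sqrt\cE$.
We discard the lines on which this sum exceeds $\lambda$, those that meet a cube with $e_P>\lambda$, and those that meet an unclean cube of side $\delta_0$.
Each of these sets has measure $\la\delta_0$.

A remaining line is partitioned by the maximal cubes all of whose subcubes on the line are clean.
On the part of the line in such a cube $P$, we have $|g-t_P|\la\lambda$.
Let $P_1,P_2$ be consecutive maximal cubes, with $P_2$ no larger than $P_1$.
The parent of $P_2$ contains an unclean cube on the line.
So we can pass from $P_1$ to $P_2$ through clean active cubes, by descending in $P_1$ towards the common endpoint until we reach the size of $P_2$.
Each active cube is used at most twice in this way, and the claim follows.

Normalize $P_0$ to have side $1$, let $t$ be a median of $g$, and let $\lambda'\la\lambda$ be the above bound on the oscillation.
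Put $S_k=\{g>t+k\lambda'\}$.
A line that meets $S_{k+1}$ is either discarded or contained in $S_k$.
The Loomis--Whitney inequality~\cite{LW} therefore gives
\[
|S_{k+1}|\le(\Xi\delta_0+|S_k|)^{D/(D-1)},\qquad|S_0|\le\tfrac12.
\]
We may assume that $\Xi\delta_0$ is small.
Then $|S_k|\la\delta_0^{2\gamma}$ for some $k=O(\log\log R)$.
The lower level sets are treated alike.
Replacing $\lambda$ by $\lambda/\Xi$, we obtain the asserted bound on $P_0$.
In this bound we may take $t$ to be a median of $f^-$ on $P_0$, which does not depend on $\lambda$.

Finally, the flights that pass through $\mathcal C$ at clearance at least $\eta_1$ are covered by $\la1$ such cubes.
By Lemma~\ref{l:good}(c), any two are joined by a chain of $\la1$ such cubes in which consecutive ones share flux $\ga1$.
The bound just proved shows that all the medians differ by $\la\sqrt\cE$, so a single $t$ can be used.
\end{proof}

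\subsection{Steering along leaves (Lemma~\ref{l:local}).}
Leaves of one kind may be cut near a singularity, but leaves of the other kind are then long and nearly flat.
This lets us make progress in any prescribed direction.

\begin{proof}[Proof of Lemma~\ref{l:local}]
Put $\xi=\Xi_1\delta$, $\cD=\cD_\xi\cap B^*$, $a=|f^+-f^-|$ and $\cE^*=\int_{B^*}a^2$.
The factor $\Xi_1$ is chosen last.

\emph{Step 1: Points with two long leaves.}
Let $s\le\xi$, and let $G$ be the set where $\mu^-,\mu^+\ge s$.
Take $r=s/\Xi$, $y\in G$ and $x'\in B(y,r)\setminus\cD$.
The point $x'$ has a long leaf of at least one kind.
By~\eqref{e:leaf}, it meets the leaf of the other kind through $y$, at a point $z$ with $|z-y|\la r$.
This point is found by minimizing $\Psi+\Phi$.
Since $f^\pm$ are constant on the respective leaves,
\[
|f^-(x')-f^-(y)|\le a(x')+a(y)+a(z).
\]
The point $z$ determines the two outer endpoints, and the positions of $y$ and $x'$ in $\Pi$ lie within $\Xi r$ of that of $z$.
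So~\eqref{e:schur} shows that the image of $dy\,dx'$ under this construction is $\la r^Ddz$.
Hence
\begin{equation}\label{e:bracket}
\int_{G\cap\frac34B^*}r^{-D}\int_{B(y,r)\setminus\cD}|f^-(x')-f^-(y)|^2\,dx'\,dy\la\cE^*.
\end{equation}

\emph{Step 2: One move.}
Let $\delta\le b\le\xi/\Xi$.
For $x\in\frac12B^*\setminus\cD$, choose a side on which its margin is at least $\xi$, and consider the corresponding leaf of radius $b$.
Moving to a uniform point of this leaf increases densities by at most a bounded factor.
Let $E_b$ consist of $\cD$ and the points whose leaf has more than a tenth of its measure in $\cD$.
Then $|E_b|\lesssim|\cD|$.

Take $s=b/\Xi$ in Step~1.
For $x\notin E_b$, Lemma~\ref{l:double}(iii) shows that four fifths of the leaf lies in $G$.
By~\eqref{e:leaf}, the leaf is within $\Xi b^2/\xi\le r/4$ of its tangent plane.
So for any unit vector $\mathbf n$, half of its points satisfy $(y-x)\cdot\mathbf n\ge-r/4$.
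Also $|f^-(x)-f^-(y)|\le a(x)+a(y)$ on the leaf.
Averaging over the leaf and using~\eqref{e:bracket}, we obtain a function $e_b$ with $\int e_b\la\cE^*$ and the following property.
For every $x\in\frac12B^*\setminus E_b$ and every $\mathbf n$, there exists $y$ with
\begin{equation}\label{e:move}
\begin{gathered}
|y-x|\le Cb/\eta_1,\qquad(y-x)\cdot\mathbf n\ge-r/4,\\
r^{-D}\int_{B(y,r)\setminus\cD}|f^--f^-(x)|^2\le e_b(x).
\end{gathered}
\end{equation}

\emph{Step 3: Steering.}
We use Step~2 with $b=\delta$, giving a radius $r$.
We also use it with a larger $b'\la\delta$, giving a radius $r'\ge100(C\delta/\eta_1)^2/r$.
Put $E=E_\delta\cup E_{b'}$ and $\bar e=\delta^{-D}\cE^*$.
We may assume that $|E|$ is a small fraction of $r^D$, for otherwise we take $E_B=B$.

Pick $x_0\in B\setminus E$ with $e_{b'}(x_0)\la\bar e$, and set $t_B=f^-(x_0)$.
By~\eqref{e:move} there is a ball $B(y_0,r')$ on which, outside $\cD$, the integral of $|f^--t_B|^2$ is $\la\cE^*$.

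Let $x\in B\setminus E$ lie outside this ball, and apply~\eqref{e:move} with $b=\delta$ and $\mathbf n$ pointing towards $y_0$.
The points $x_1\in B(y,r)$ with $(x_1-x)\cdot\mathbf n\ge r/4$ have measure $\gtrsim r^D$, and they satisfy $|x_1-y_0|\le|x-y_0|-r/8$.
By Markov's inequality one of them lies outside $E$ and has
\[
e_\delta(x_1)\la\bar e,\qquad|f^-(x_1)-f^-(x)|^2\lesssim e_\delta(x).
\]
We can also require $|f^-(x_1)-t_B|^2\la\bar e$ in case $x_1\in B(y_0,r')$.
Repeating this $\la1$ times brings us into $B(y_0,r')$.
Thus $|f^-(x)-t_B|^2\la e_\delta(x)+\bar e$, and integration gives the lemma with $E_B=E\cap B$.
\end{proof}

\section{Pairs of Nearly Singular Events.}\label{s:double}

In this section $Q$ is good, and all paths lie in $19Q$ and have at most $N$ collisions.
The paths we start from lie in $10Q$, and they are modified $(\log\log R)^{O(1)}$ times by bounded amounts, so they never leave $19Q$.

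The \emph{measure} $|\cA|$ of a set of paths is the sum, over words, of the measure of the lines that carry their first segments.
If all the paths start at one fixed point, we use the measure of their initial directions instead.
Reflections preserve the measure on lines.
Moreover, a line carries segments of paths with $\la1$ different words, since it is enough to choose the two adjacent balls and the number of collisions on each side.
So passing from paths to subpaths loses a factor $\la1$.

\subsection{Proof of Lemma~\ref{l:double}.}
An endpoint $q$ of a path, with direction $v$, is \emph{$\epsilon$-singular} if $|g_a(q)|\le\epsilon$ for some center $a$, and in addition
\[
\text{either}\quad(v\cdot n_a(q))^2\le\epsilon,\qquad\text{or}\quad|g_b(q)|\le\epsilon\text{ for some }b\ne a.
\]
We call these \emph{tangent} ends and \emph{edge} ends respectively.

A path can be \emph{trimmed} at a site of depth $\mu$, which produces a $3\mu$-singular end on the line that arrives at the site.
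For a near miss, or when $\mu=u_j^2$, we simply stop at the site.
Otherwise, one of the two half lines has a first point with $g_{c_j}\le\mu$ and $g_c\le\mu$ for some $c\ne c_j$.
If it is on the incoming half line we stop there.
If it is on the outgoing one, we prolong the incoming segment to its mirror image in the tangent plane, which is at distance at most $2\mu$ from it.
Points of the incoming segment that precede the site and have clearance more than $\mu$ are not removed.

Two sites of small depth need not be independent events, since a single passage near an edge produces many of them.
To separate events we use the following notion.
A \emph{$K$-gate} of \emph{height} $y$ is a straight part of a path, of length $l\le1$, on which $y\le\cl\le Ky$, and such that either $Kl\ge1$, or its points are within $Kl$ of three different spheres.
A flight of length $\tau$ is a \emph{wedge flight} if $\tau\le\eta$ and no third ball is within $10\tau$ of it.

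\begin{lemma}\label{l:gates}
There exists $K_0\la1$ such that every flight other than a wedge flight contains a $K_0$-gate.
For $y\ge R^{-10}$, the lines that contain a $K$-gate of height at most $y$ have measure $\la K^Cy^2$.
\end{lemma}

\begin{lemma}\label{l:tails}
Let $\epsilon\le\xi\le1$.
Let $\cA$ be a set of paths which either have two $\epsilon$-singular ends ($k=2$), or start at a fixed point on a sphere and have an $\epsilon$-singular final end ($k=1$).
Suppose each path consists of a \emph{core} and a \emph{tail} at each singular end, such that:
\begin{itemize}
\item all sites in the core have depth at least $\xi$;
\item next to each tail, the core ends with a gate of height at least $2\xi$;
\item every flight contained in a tail is a wedge flight.
\end{itemize}
Then $|\cA|\la(\epsilon/\xi)^k|\cA'|$ for a set $\cA'$ of paths of the same kind with $3\xi$-singular ends.
Each path in $\cA'$ contains a deformation of the core of a path in $\cA$, in which points move by at most $\xi/100$ and depths change by at most ten percent.
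\end{lemma}

Here and below $\epsilon$ is at least a fixed negative power of $R$, so that there are $O(\log R)$ dyadic scales.

\begin{proof}[Proof of Lemma~\ref{l:double}]
Let $Z(n,K)$ be the supremum, over $\epsilon\ge R^{-10}$, of $\epsilon^{-2}$ times the measure of the paths that have at most $n$ collisions, two $\epsilon$-singular ends, and a $K$-gate.
We claim that for $K\ge K_0$,
\begin{equation}\label{e:halving}
Z(n,K)\le\Xi\bigl(K^C+Z(\lfloor n/2\rfloor,2K)\bigr),
\end{equation}
where $\Xi$ does not depend on $n$ or $K$, and the last term is absent when $n=0$.

Given such a path, list its gate, and one gate in each other flight that is not a wedge flight.
Let the core run from the first listed gate to the last.
Let $\xi$ be the minimum of the depths in the core and of half the heights of these two gates.
Divide the paths into those with $\xi\le\epsilon$, and $O(\log R)$ classes on which $\xi$ is constant up to a factor $2$.
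Apply Lemma~\ref{l:tails} to the latter classes, and leave the first class unchanged.
With $\xi'=\max\{\xi,\epsilon\}$, it remains to show that each resulting set of paths, whose ends are $C\xi'$-singular, has measure at most $(\xi')^2$ times the right side of~\eqref{e:halving}.

If $\xi$ was attained at a gate, the new path has a $2K$-gate of height $O(\xi')$, and Lemma~\ref{l:gates} applies.
Otherwise, between two $2K$-gates, it has a collision or a minimum of some $g_c$ whose depth is $O(\xi')$ and less than both heights.
Trimming there from either side gives two paths.
Each has $C\xi'$-singular ends and a $2K$-gate, and one of them has at most $n/2$ collisions.
This proves~\eqref{e:halving}.
Iterating it $O(\log N)$ times gives
\begin{equation}\label{e:Z}
Z(N,K_0)\la1.
\end{equation}

Now take a point of the chart, and join its past and future pieces.
After enlarging $K_0$, there is a $K_0$-gate of height $\eta_1/2$ across $\Pi$.
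List this gate, and one gate in each other flight that is not a wedge flight.
Put the point in $\cD_\xi$ if a listed gate has height at most $2\xi$, or if a listed gate separates two sites of depth at most $\xi$.
Lemma~\ref{l:gates}, trimming and~\eqref{e:Z} give~(i).
The gate across $\Pi$ gives~(ii).

For~(iii), follow $y$ from the fixed initial point of the leaf, and trim at a site of its future piece with depth at most $s$.
Let the core end at the last listed gate before this site.
Since $y\notin\cD_\xi$, Lemma~\ref{l:tails} applies with $k=1$, and with $3s$ and $b$ in place of $\epsilon$ and $\xi$ (if $3s>b$ there is nothing to prove).
The deformed paths cross $\Pi$ in the leaf of radius $2b$.
On this leaf the measure of initial directions is comparable to a constant multiple of $dq$, and~(iii) follows.
\end{proof}

\subsection{Gates are rare (Lemma~\ref{l:gates}).}

\begin{proof}[Proof of Lemma~\ref{l:gates}]
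For the first claim, apply Lemma~\ref{l:good}(b) to a part of the flight of length $\min\{\tau,\eta\}$, with $y$ its largest clearance.

For the second, consider gates whose length is comparable to a dyadic number $l$.
If $Kl\ge1$, then Lemma~\ref{l:good}(b) gives $Ky\ga K^{-2}$, and the bound is trivial.
If $l\le Ky$, the line spends time $K^2y$ within $2K^2y$ of three spheres, and (G3) with $\theta=1$ gives the bound for all such $l$ at once.

Otherwise, by (G1), there is a center $a$ with $0\le g_a\le Ky$ on a subsegment of length $\ga l$.
Since $g_a$ is convex, $|v\cdot n_a|\la Ky/l$ on the middle third of that subsegment.
By (G3) these phase points have volume $\la K^Cy\cdot(y/l)\cdot l^2$.
We divide by the time $\ga l$ spent there, and sum over $l$.
\end{proof}

\subsection{Sliding singular ends (Lemma~\ref{l:tails}).}
We first slide an end as far as the margin of the path allows.

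\begin{lemma}\label{l:slide}
Let $\cA$ be a set of paths with $k$ ends that are $\epsilon$-singular, the other end being fixed on a sphere if $k=1$.
Suppose each path has margin at least $\xi\ge\epsilon$, and contains a point with clearance at least $\xi$.
Then $|\cA|\la(\epsilon/\xi)^k|\cA'|$ for a set $\cA'$ of paths with $\xi$-singular ends.
These are obtained from paths in $\cA$ by deformations as in Lemma~\ref{l:deform}, with $r\le\xi/\Xi$, and by shifting endpoints along the end segments within distance $\xi/\Xi$ of a sphere.
\end{lemma}

\begin{proof}
Let $r=\xi/\Xi$, with $\Xi$ sufficiently large.
We may assume $\epsilon\le r$, and we may fix the word, the type of each end, and the balls $a,b$ involved.
We describe the final end, the initial one being symmetric.

For an edge end, label the balls so that $\theta=|v\cdot n_a|\ge|v\cdot n_b|$, and fix the sign of $v\cdot n_a$.
Assume for now that $\theta^2\ge\xi$.
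For a tangent end put $\theta=\sqrt\xi$.
Since $\mu_n\ge\xi$, the balls $a,b$ differ from $c_n$, and~\eqref{e:utau} holds for the end segment.
This segment contains a point with $g_a\ge\xi$, namely $q_n$, or the given point if $n=0$.
So in both cases its length $\tau$ satisfies $\theta\tau\gtrsim\xi$.

We attach to the last line a contact point $\pi$ and a number $f$.
For a tangent end, $\pi$ is the point nearest to $a$, and $f=g_a(\pi)$.
For an edge end, $\pi$ is the nearby intersection with $\partial B_a$, and $f=g_b(\pi)$.
In both cases $|f|\le C\epsilon$.
If the line is varied, and $J$ is its transversal displacement at $\pi$, then $df=\mathbf e\cdot J$, where respectively
\[
\mathbf e=n_a\qquad\text{or}\qquad\mathbf e=n_b-\frac{v\cdot n_b}{v\cdot n_a}\,n_a.
\]
The vector $\mathbf e$ is perpendicular to $v$, and $|\mathbf e|\gtrsim\eta$ by (G2).

For $\Gamma\in\cA$, let $\mathcal N(\Gamma,r)$ consist of the paths with the same word whose singular ends are replaced by points of the perpendicular discs of radius $r$ at the contact points of $\Gamma$.
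Over $\mathcal N(\Gamma,5r)$, the direction changes by $O(r/\tau)$ and the contact point by $O(r/\theta)$.
Both are $O(\theta r/\xi)$, and the second is also $O(\tau r/\xi)$.
Thus, in the coordinates of the discs,
\[
df=\mathbf e(\Gamma)\cdot dq_{n+1}+O(r/\xi),
\]
and $r/\xi$ is much smaller than $\eta$.
By Lemma~\ref{l:deform}(ii), the paths with $|f|\le C\epsilon$ at all $k$ singular ends form a fraction $\la(\epsilon/r)^k$ of $\mathcal N(\Gamma,5r)$.

The same estimates show that if $\mathcal N(\Gamma,r)$ and $\mathcal N(\Gamma',r)$ contain paths on the same lines, then $\Gamma'$ lies on the lines of a path in $\mathcal N(\Gamma,5r)$.
Choose a maximal family of neighborhoods $\mathcal N(\Gamma,r)$ that are disjoint in this sense.
Let $\cA'$ consist of their paths, stopped at their own contact points.
These have $Cr$-singular ends, and $|\cA|\la(\epsilon/r)^k|\cA'|$.

It remains to treat edge ends with $\theta^2<\xi$.
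Sort them by the dyadic size of $\theta$.
If $\theta^2>\epsilon$, apply the above with $\theta^2$ in place of $\xi$, using the smaller value of $\theta$ if there are two.
The end in question is then a $C\max\{\theta^2,\epsilon\}$-singular tangent end.
After at most two such steps we are in the case already treated.
\end{proof}

A tail may contain many collisions, and we can not afford to use Lemma~\ref{l:slide} once for each of them.
Fortunately their depths are comparable.

\begin{lemma}\label{l:wedge}
Suppose collisions $1,\dots,n$ are joined by wedge flights.
Then $\mu_3,\dots,\mu_{n-2}$ agree up to a factor $Cn^3$.
The depth of any near miss on these flights is at least five times that of an adjacent collision.
\end{lemma}

\begin{proof}
Of two consecutive flights, the longer has all their balls within its own length.
So the collisions alternate between two balls, whose centers are less than $2$ apart by (G2).
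Let $1<j<n$, let $b$ be the ball that is not hit at $q_j$, and put $e=b-c_j$.
Then
\[
e\cdot v_j=u_j+\tau_j+u_{j+1},\qquad-e\cdot v_{j-1}=u_j+\tau_{j-1}+u_{j-1}.
\]
Since $v_j-v_{j-1}=2u_jn_j$ and $|e|\le2$, adding these gives
\begin{equation}\label{e:concave}
\tau_{j-1}+\tau_j\le2u_j-u_{j-1}-u_{j+1}.
\end{equation}
So $(u_j)$ is concave and positive, and $u_2,\dots,u_{n-1}$ agree up to a factor $n$.
Dividing~\eqref{e:concave} by $u_j$, summing, and using $x+1/x\ge2$, we get $\sum_{1<j<n}(\tau_{j-1}+\tau_j)/u_j\le2$.

Computing $|q_j-b|^2-1$ along each of the two adjacent flights gives
\[
\tau_j(\tau_j+2u_{j+1})=\tau_{j-1}(\tau_{j-1}+2u_{j-1}).
\]
With $I_j=\tau_ju_ju_{j+1}$, this reads $I_j(1+\tau_j/2u_{j+1})=I_{j-1}(1+\tau_{j-1}/2u_{j-1})$.
Hence $I_2,\dots,I_{n-2}$ agree up to a constant factor.

Finally, $\mu_j\le g_{c_j}(q_{j+1})\le2u_j\tau_j$, because $\tau_j\le2u_j$.
This also proves the statement on near misses.
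In the other direction, dividing the adjacent flights at their midpoints shows that
\[
2\mu_j\ge\min\{u_j\tau_j,\ u_{j+1}\tau_j,\ u_j\tau_{j-1},\ u_{j-1}\tau_{j-1}\}.
\]
For $3\le j\le n-2$, each of these products is one of the above $I_i$ divided by one of $u_2,\dots,u_{n-1}$.
The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:tails}]
We may assume that $N$ is large.
We repeat the following round, in which $\epsilon$ denotes the current level of the singular ends.
Let $\xi_1$ be the smaller of $\xi$ and the margin of the path.
Sort the paths by the dyadic size of $\max\{\epsilon,\xi_1\}$, and apply Lemma~\ref{l:slide} at level $\xi_1$ to the classes with $\xi_1>\epsilon$.
If $\xi_1\ge\xi/N^4$, stop.
Otherwise a site of least depth lies in a tail.
Trim that tail at its innermost site of depth at most $N^4\xi_1$, and replace $\epsilon$ by $\epsilon'=\max\{\epsilon,3N^4\xi_1\}$.
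The measure of the old class is $\la(\epsilon/\epsilon')^k$ times that of the new one.

Each round removes a site of least depth, and everything beyond it.
If this site is one of the collisions $3,\dots,n-2$ of the original tail, then all of them are removed, by Lemma~\ref{l:wedge}.
It is never a near miss on a wedge flight.
If it is a near miss on the flight containing the gate, that flight becomes an end segment and the tail has no sites left.
So each tail is trimmed at most six times.
The deformations are therefore as small as stated, and multiplying the estimates of the rounds proves the lemma.
\end{proof}

\section{Lower Bounds on the Diffusivity.}\label{s:lower}

\subsection{Proof of Proposition~\ref{p:lower}.}
Say that two chambers are \emph{linked near} a box $Q$ if they are equal, or are joined by a chain of sound pieces that stay within distance $3R$ of $Q$.
This is an equivalence relation, and it depends only on the configuration within distance $4R$.
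Call $Q$ \emph{defective} if all boxes meeting $11Q$ are good, but some two chambers centered in $6Q$, in the same component of $\V_\infty\cap7Q$, are not linked near $Q$.

\begin{lemma}\label{l:defect}
A box is defective with probability $O(R^{-1-1/(3d)})$.
\end{lemma}

The point is that the exponent exceeds $1$, so defects are too few to block a planar rectangle of size $R$.

\begin{proof}[Proof of Proposition~\ref{p:lower}]
Two given chambers of $\V_\infty$ lie in the same component of $\V_\infty\cap7Q$ when $Q$ contains the origin and $R$ is large.
So the first assertion follows from Lemmas~\ref{l:good}, \ref{l:visits} and~\ref{l:defect}.

For~\eqref{e:dirichlet} we use a standard fact (see~\cite{LSS} and~\cite[Chapter~11]{Gri}).
Consider site percolation on $\Z^2$ with a given range of dependence, and with density sufficiently close to $1$.
With probability tending to $1$, a $3n\times n$ rectangle has at least $n/C$ disjoint open crossings in the long direction, all of them in the infinite cluster.

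Consider a layer of boxes parallel to $e_1$ and $e_2$, and the vacant curves $\Sigma_Q$ of Lemma~\ref{l:curves}.
Call $Q$ \emph{open} if all boxes meeting $11Q$ are good, and $\Sigma_Q$ is connected in $\V\cap5Q$ to the curves of its four neighbors.
This has probability tending to $1$.
The \emph{base} of $Q$ is the first chamber, in lexicographic order, that is connected to $\Sigma_Q$ in $\V\cap4Q$, if there is one.
Call two neighboring boxes \emph{wired} if their bases exist and are linked near one of them.

In the infinite open cluster all bases exist, by (G4), and lie in $\V_\infty$.
Two neighbors in this cluster are wired unless they are defective.
With probability tending to $1$, a rectangle of size $3R\times R$ has at least $R/(CL)$ disjoint crossings in this cluster, and at most $R^{1-1/(4d)}$ defective boxes.
It therefore has a wired crossing.
Wiring has a range of dependence $O(R)$, so we can renormalize once more at the scale $R$.

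We now fix a sufficiently large $R$, and let constants depend on it.
For large $n$, with probability at least $1/2$, a planar square of side $n$ has at least $n/C$ wired crossings in the direction $e_1$.
Each box is used by boundedly many of them.
They belong to an infinite wired cluster, so their bases lie in $\V_\infty$.
Each crossing gives a sequence of stations in which consecutive stations $c,c'$ are at bounded distance and satisfy the conclusion of Lemma~\ref{l:visits}(iii).

Given $\psi$, put $H(c)=c\cdot e_1+\psi(\omega,c)$, and
\[
D(c)=h(c)^2\sum_{j\le R^{30}}\E\bigl[|H(Y_j)-H(c)|^2\bigm|\omega,\ Y_0=c\bigr].
\]
For consecutive stations we have $|H(c)-H(c')|^2\le D(c)/(p_0h(c)h(c'))$.
For large $n$, the function $H$ increases by at least $n/2$ along each crossing.
Hence, with probability at least $1/2$,
\[
n^2\le C\sum_{c,c'}\Bigl(\frac{D(c)}{h(c)h(c')}\Bigr)^{1/2}.
\]
The sum is over pairs of stations of $\V_\infty$ at bounded distance from each other and from the square.
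By stationarity of the chain, the expected sum of $D$ over a cell is at most $C\,\E_0|H(Y_1)-H(Y_0)|^2$.
Taking expectations, and using Cauchy--Schwarz and Lemma~\ref{l:visits}(ii), we obtain $1\le C\,\E_0|H(Y_1)-H(Y_0)|^2$.
The constant does not depend on $\psi$, which proves~\eqref{e:dirichlet}.
\end{proof}

\subsection{Linking nearby chambers (Lemma~\ref{l:defect}).}

\begin{proof}[Proof of Lemma~\ref{l:defect}]
Assume that all boxes meeting $11Q$ are good.
Call a flight $x$ that starts in $9Q$ \emph{tame} if $x\notin\cX$, the function $F_R$ vanishes at the flight leaving the last ball of $w^+(x)$, and the same is true for the time reversal of $x$.
By Lemma~\ref{l:occupy} and~\eqref{e:phi}, the flux of the other flights starting in $9Q$ has expectation $\la R^{2\alpha-2\gamma}$ on our event.

A tame flight lies in a sound piece that contains both of its windows.
Visits take time $O(\log R)$, so the middles of the windows lie between the two visits of this piece.
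Assign to the flight the class, under linking near $Q$, of the two chambers visited.
If two tame flights share a window, Lemma~\ref{l:swap}(i) produces a sound piece from the first chamber of one to the last chamber of the other.
So they have the same class.

Fix a class.
Put $f^\pm(x)=1$ if $w^\pm(x)$ is a window of a tame flight in this class, and $f^\pm(x)=0$ otherwise.
Then $f^+=f^-$ on tame flights.
A tame flight that leaves the end of a visit has the class of the chamber visited.

If $Q$ is defective, choose the class of one of the two chambers in question.
By~\eqref{e:visit} and Proposition~\ref{p:sobolev} with $\lambda=1/3$, the flights that are not tame must then have flux $\ga R^{-2\alpha}$.
By Markov's inequality this has probability $\la R^{4\alpha-2\gamma}$, and $2\gamma-4\alpha>1+\frac1{3d}$.
\end{proof}

\appendix
\section{Deformations of trajectories.}\label{a:deform}

\begin{proof}[Proof of Lemma~\ref{l:deform}]
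Choose an orthonormal frame on the first segment, with first vector $v_0$, and reflect it at each collision.
In this frame a transversal displacement is a continuous, piecewise linear function $J$ with values in $\R^{d-1}$.
The second variation of length is
\[
\mathcal Q(J)=\sum_{j=0}^n\frac{|J_{j+1}-J_j|^2}{\tau_j}+\sum_{j=1}^n\Bigl(2u_j|J_j|^2+\frac{2(J_j\cdot\hat n_j)^2}{u_j}\Bigr),
\]
where $\hat n_j$ denotes the transversal coordinates of $n_j$.
Its restriction $\mathcal Q_0$ to $J_1,\dots,J_n$ is positive definite, so the path depends smoothly on its endpoints.
The Hessian of $\cL$ is the minimum of $\mathcal Q$ over $J_1,\dots,J_n$, and on perpendicular hyperplanes
\begin{equation}\label{e:delta}
\Delta=\frac{\prod_j\tau_j^{1-d}}{\det\mathcal Q_0}.
\end{equation}
The bounds on the Hessian in~(iii) follow from the minimum formula.

Move the endpoints at speed at most $1$, and denote derivatives by dots.
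For the minimizing $J$, the function $|J|^2$ is convex in time, so $|J|\le1$.
In the arclength parametrization the longitudinal displacement is constant along the path, so points move with bounded speed.
Moreover $|\dot q_j|=|\dot n_j|\le1/u_j$ and $|\dot v_j|\le2/\tau_j$.
Using~\eqref{e:utau} and $u_j^2\ge\xi$, we get
\[
|\dot\tau_j|\le C_d\tau_j/\xi,\qquad|\dot u_j|\le C_du_j/\xi.
\]
A point of $H_j$ at distance $s$ from $q_j$ has $g_{c_j}\ge su_j$, and moves with speed $O(1+s/\tau)=O(1+g_{c_j}/\xi)$.
So all depths have logarithmic derivative $O(1/\xi)$.
In particular they remain positive, no flight meets a new ball, and the deformation continues for the stated range of $r$.
This proves~(i).

The initial frame can be chosen to move with speed $O(|\dot v_0|)$.
We have $|\dot v_0|\le|\dot v_j|+4\sum_i|\dot n_i|$, so the derivatives of the $j$-th frame and of $\hat n_j$ are $O(1/\tau_j+n/\sqrt\xi)$.
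This is $O((n+1)u_j/\xi)$.
Since $4|J\cdot\hat n||J|\le2u|J|^2+2(J\cdot\hat n)^2/u$, it follows that
\[
|\dot{\mathcal Q}|\le C_d\,\frac{n+1}\xi\,\mathcal Q
\]
as quadratic forms.
This bound passes to the minimum over interior values.
Together with~\eqref{e:delta} and the bound on the frames, it gives~(ii) and the rest of~(iii).
\end{proof}

The next proof is a finite difference version of the usual monotone quadratic form for dispersing billiards (see~\cite{CM}).

\begin{proof}[Proof of Lemma~\ref{l:contract}]
At corresponding collision points put $\delta=q-q'$, so that $|\delta|\le2$, and define
\[
P=\delta\cdot(v-v'),\qquad Y=|\delta|^2-\tfrac14\bigl(\delta\cdot(v+v')\bigr)^2.
\]
Since $v-v'$ is perpendicular to $v+v'$, we have $P^2\le Y|v-v'|^2$.

At a collision $\delta=n-n'$.
Hence $P$ increases by $(u+u')|\delta|^2$, and $\delta\cdot(v+v')$ changes by $(u-u')|\delta|^2$.
So $Y$ changes by at most twice the increase of $P$.

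Along a flight, with $\bar\tau=(\tau+\tau')/2$, the vector $\delta$ changes by $\bar\tau(v-v')+\frac12(\tau-\tau')(v+v')$.
Hence $P$ increases by $\bar\tau|v-v'|^2$.
Write $Y=|\delta^\perp|^2+s^2|v-v'|^2/4$, where $s$ is the component of $\delta$ along $v+v'$.
The first term changes by $\bar\tau$ times the sum of the old and new values of $P$.
The second changes by at most twice the increase of $P$.

Divide the first piece into blocks of flights with duration between $\ell$ and $2\ell$.
The corresponding durations of the second piece differ by at most $4$.
In a block the velocity turns by at least $1/(4\ell)$, since otherwise the trajectory would stay within $1/4$ of a segment of length $\ell$.
Thus $\sum u\ge1/(8\ell)$.

Let $I$ be the increase of $P$ over a block, and let $M$ be the maximum of $|P|$ there.
At some collision $Y\le8\ell I$, and so $Y\le C\ell(I+M)$ throughout the block.
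On some flight $|v-v'|^2\le CI/\ell$.
Hence $\min|P|^2\le C(I+M)I$, which gives $M\le CI$.

So $|P|$ decreases by a fixed factor in each block where $P\le0$, and increases by a fixed factor in each block where $P\ge0$.
Since $P$ is increasing and $|P|\le4$, it is exponentially small away from the ends, and so are its increments.
If the final points agree, then $P\le0$ throughout.
\end{proof}

\section{Percolation of the vacant set.}\label{a:perc}

\begin{lemma}\label{l:chamber}
Let $x\in\R^d$, and let $V$ be the cube of side $L$ centered at $x$.
The probability that the component of $x$ in $\V\cap V$ reaches $\partial V$, and contains no chamber, is at most $\exp(-L/(C\log^3L))$.
\end{lemma}

\begin{proof}
The \emph{block} of a cell consists of that cell and the cells that touch it.
Let $V_j$ be the cube of cells within $10j$ cells of the one containing $x$, and let $\mathcal C_j$ be the component of $x$ in $\V\cap V_j$.
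Let $E_j$ be the event that $\mathcal C_j$ reaches $\partial V_j$ and contains no chamber.
These events decrease.
It suffices to show that, for $J=i+\lceil C\log L\rceil$ and $V_J\subset V$,
\begin{equation}\label{e:layers}
\Prob(E_i\setminus E_J)\ge\frac{\Prob(E_J)}{C\log^2L}.
\end{equation}

Let $N_j$ be the number of cells of $V_J$ outside $V_j$ that meet $\mathcal C_J$.
On $E_J$ we have $L^d\ge N_i\ge\dots\ge N_{J-1}\ge1$.
So there exist $j\in[i,J-2]$ and a dyadic $n$ with $N_j\le n\le4N_{j+1}$.
Guess $(j,n)$ uniformly among the $O(\log^2L)$ possibilities.

Reveal the blocks of the cells of $V_j$.
Then repeat the following step.
Consider the component of $x$ in the vacant part of those cells of $V_J$ whose blocks are fully revealed.
If it meets a cell of $V_J$ whose block is not fully revealed, reveal one more cell of that block.
This finds $\mathcal C_J$ in at most $3^dN_j$ steps.
Stop just before a step chosen uniformly from $1,\dots,3^dn$, and choose $Z$ uniformly in the block of the cell about to be revealed.

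Say that we succeed if $E_i$ holds, the block of $Z$ is entirely unrevealed, and $Z$ is a cell of $V_J$ that meets $\mathcal C_J$.
For each of the cells counted by $N_{j+1}$, there is a step at which its block is first entered.
So success has probability at least $\Prob(E_J)/(C\log^2L)$.

If the block of $Z$ is unrevealed, resample it, which preserves the law of $\omega$ and the event $E_i$.
With probability at least $1/C$, the cell $Z$ becomes a chamber and the rest of its block becomes empty.
After a success, a vacant curve from $x$, stopped on reaching $Z$, is still vacant, and it can be continued to the center of $Z$.
The new configuration is thus in $E_i\setminus E_J$, which proves~\eqref{e:layers}.
\end{proof}

The last lemma is where we use that $\rho$ is strictly below $\rho_c$.
Its proof adapts the argument of Grimmett and Marstrand~\cite{GM}, in the seedless form of~\cite{DKT}, to the vacant set.

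\begin{lemma}\label{l:curves}
Let $d\ge3$ and $\rho<\rho_c$.
One can assign to each box $Q$ a possibly empty vacant curve $\Sigma_Q\subset Q$, using only $\omega$ and independent auxiliary variables in $2Q$, so that the following holds.
With probability tending to $1$ as $L\to\infty$, the curve $\Sigma_Q$ is nonempty and is connected in $\V\cap5Q$ to the curves of the four boxes $Q\pm Le_1$ and $Q\pm Le_2$.
\end{lemma}

\begin{proof}
Fix $\rho<\rho_1<\rho_2<\rho_3<\rho_c$.
To \emph{sprinkle} is to empty each unit cube of its centers, independently with a small probability.
If $\rho'<\rho''$, then a Poisson process of intensity $\rho''$, after a sufficiently weak sprinkling, still dominates one of intensity $\rho'$.
This is seen by comparing the tails of the counts in a unit cube.

\emph{Step 1: Reaching a part of a face.}
Divide each face of $[-n,n]^d$ into $2^{d-1}$ orthants.
We claim that for any $\epsilon>0$ there exist large $n_0<n$ with the following property.
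For every connected set $S\subset[-n_0,n_0]^d$ of diameter at least $n_0/2$, and every orthant $O$, the sets $S$ and $O$ are joined by a vacant curve in $[-n,n]^d$ with probability at least $1-\epsilon$, at intensity $\rho_3$.

Indeed, $S$ contains many points that are far apart, so by mixing it meets the unbounded component with high probability.
By Harris' inequality and symmetry, $[-n_0,n_0]^d$ is joined to $O$ with high probability, uniformly in $n$.
By uniqueness of the unbounded component~\cite{MR}, all vacant curves from $[-n_0,n_0]^d$ to the outer boundary are connected in $[-n,n]^d$ with high probability, once $n$ is large.

\emph{Step 2: One exploration step.}
Work at intensity $\rho_2$.
Suppose we have found a connected vacant set $\mathcal C$ of diameter at least $n$, after some sprinklings.
Suppose we have revealed exactly the union $W$ of the unit cubes within distance $2$ of $\mathcal C$.
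Let $x$ be within distance $4+\sqrt d$ of $\mathcal C$, and let $O$ be an orthant of the cube $V=x+[-n,n]^d$.
We want to extend $\mathcal C$ to within distance $4+\sqrt d$ of $O$, and may assume that $\dist(O,W)>2$.

Call a unit cube \emph{useful} if it contains a point at distance $2$ from $W$ that is joined to $O$ by a vacant curve in $V$ staying at distance at least $2$ from $W$.
This depends only on unrevealed centers.
Resample $W$, and add independent centers to raise the intensity to $\rho_3$.
If there are at most $k$ useful cubes, the added balls cover them all with probability at least $C^{-k}$, and then no vacant curve in $V$ joins $\mathcal C$ to $O$.
By Step~1, there are thus more than $k$ useful cubes with conditional probability at least $1-C^k\epsilon$.

Now sprinkle afresh near $V$.
If $k$ is large, then with high probability all unit cubes within distance $10d$ of some useful cube are emptied, which joins $\mathcal C$ to $O$.
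We then enlarge $\mathcal C$ by exploring its vacant connections within distance $10d$ of $V$.
Choosing first the strength of the sprinkling, then $k$, and then $\epsilon$, we can make the conditional probability of success as close to $1$ as we wish.

\emph{Step 3: Slabs.}
Consider the coarse lattice $10n\Z^{d-1}\times\{0\}$.
Suppose $x$ is within sup distance $2n$ of one of its sites.
In at most $14$ steps, choosing each orthant so that the transversal coordinates move towards the axis, we come within $2n$ of a prescribed neighboring site.
We test the coarse edges in this way one at a time, each at most once.
Each unit cube is sprinkled a number of times that is bounded in terms of $d$.
The set of sites reached dominates a cluster of bond percolation with parameter close to $1$.
Since $d-1\ge2$, in such a percolation any two sites of a coarse cube are connected inside it with probability at least $1/2$.

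We start the exploration by requiring a ball of radius $10n$ to be vacant.
By Harris' inequality, we may also require bounded neighborhoods of two given points to be vacant.
We conclude that at intensity $\rho_1$, any two points of a slab $[0,s]^{d-1}\times[0,50n]$, with $s\ge50n$, are joined by a vacant curve in the slab with probability at least $1/C$, uniformly in $s$.

\emph{Step 4: The curves.}
Couple $\omega$, independently over unit cubes, with a process $\omega_1$ of intensity $\rho_1$, so that $\omega$ is contained in a sprinkling of $\omega_1$.
Let $\Sigma_Q$ be a curve in $Q$ that is vacant for $\omega_1$ and joins an integer point of the bottom face to the top face, if there is one.
Here height is measured along $e_d$.
The box contains $L/C$ well separated slabs perpendicular to $e_1$, so such a curve exists with probability at least $1-e^{-L/C}$.

Fix integer points on the bottom faces of two neighboring boxes.
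Explore their $\omega_1$-vacant components, inside the respective boxes, up to a height $s$.
This reveals only centers below height $s+1$.
Suppose both components reach height $s$.
With conditional probability at least $1/C$, the points above the two arrival points are joined in a horizontal slab of $5Q$ that starts at height $s+2$, and the sprinkling opens the two short vertical segments leading to it.
We have $L/C$ such trials at well separated heights.
So the probability that both components reach the top, without being connected in $\V\cap5Q$, is at most $e^{-L/C}$.
A union bound over the starting points completes the proof.
\end{proof}

\end{document}
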